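\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\def\bE{{\mathbb{E}}}
\def\bP{{\mathbb{P}}}
\def\bR{{\mathbb{R}}}
\def\bZ{{\mathbb{Z}}}
\def\cC{{\mathcal{C}}}
\def\cD{{\mathcal{D}}}
\def\cF{{\mathcal{F}}}
\def\cG{{\mathcal{G}}}
\def\cN{{\mathcal{N}}}
\def\cY{{\mathcal{Y}}}
\def\cZ{{\mathcal{Z}}}
\def\ve{\varepsilon}
\def\hker{\mathfrak{p}}
\def\lt{\mathfrak{l}}
\def\con{\leftrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Random-Bond Interfaces]
{Random-Bond Ising and Potts Interfaces in Two Dimensions:
Tracy-Widom Fluctuations at Weak Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 82B44; Secondary 60H15, 60K35, 82B24}
\keywords{Domain Wall, KPZ Equation, Ornstein-Zernike Theory,
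Random-Cluster Model, Wiener Chaos}

\begin{abstract}
Directed polymers in random media were introduced as a simplified description
of domain walls in random-bond ferromagnets. This paper proves weak
Kardar-Parisi-Zhang universality for the domain walls themselves, in the planar
Ising and Potts models at every temperature below the critical one. For a wall
of length $N$ and disorder of strength $\ve\asymp N^{-1/4}$, the centered free
energy converges to the solution of the KPZ equation. For
$N^{-1/4}\ll\ve\leq N^{\delta-1/4}$, with an absolute $\delta>0$, the free
energy has Tracy-Widom fluctuations of order $\ve^{4/3}N^{1/3}$ and the wall
wanders on the scale $\ve^{2/3}N^{2/3}$.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:Intro}

Consider the Ising ferromagnet on the square lattice with Gibbs weight
\begin{equation}\label{Ising}
\exp\Big(\sum_{e=\{i,j\}}J_e\,s_is_j\Big),\qquad J_e=J+\ve\omega_e,
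\end{equation}
where $J$ exceeds the critical coupling and the $\omega_e$ are bounded iid
random variables with mean zero and variance one. Reversing the signs of the
$N$ bonds that cross a horizontal segment forces a domain wall between the ends
of the segment. If $Z_N$ is the ratio of the partition functions with and
without this defect, then $-\log Z_N$ is the free energy of the wall.

If $\ve=0$, then Ornstein-Zernike theory applies:
$Z_N\asymp N^{-1/2}e^{-\tau N}$, and the wall rescales to a Brownian bridge
\cite{CIV}.

If $\ve>0$ is fixed, then, according to Huse and Henley \cite{HH,HHF}, the free
energy should fluctuate on the scale $N^{1/3}$ and the wall on the scale
$N^{2/3}$. This prediction is one of the origins of the Kardar-Parisi-Zhang
(KPZ) universality class \cite{KPZ}.

If $\ve\to0$ as $N\to\infty$, then the weak form of the universality conjecture
says that the wall is described by the equation
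\begin{equation}\label{SHE}
u_t(t,y)=\tfrac12u_{yy}(t,y)+u(t,y)\diamond\dot W(t,y),\qquad u(0,\cdot)=\delta_0,
\end{equation}
with space-time white noise $\dot W$. Results of this kind are known for two
simpler models:
\begin{enumerate}
\item The directed polymer, in which the wall is a random walk collecting
independent energies. It converges to \eqref{SHE} for $\ve\asymp N^{-1/4}$
\cite{AKQ1,CSZ}. For $\ve=N^{-\gamma}$, $\gamma<1/4$, Tracy-Widom fluctuations
are proved in \cite{KQ} under moment matching conditions, and in
\cite{Ransford} for general weights and $\gamma>1/5$.
\item The Wick-ordered heat equation with planar Gaussian white noise. This
model is undirected, and its solution converges to \eqref{SHE} far from the
origin \cite{QRV}.
\end{enumerate}
Renewal methods have also been applied to undirected polymers in random media,
for example in \cite{IV}, but, as noted in \cite{QRV}, they have identified the
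fluctuations only in Gaussian regimes. We know of no KPZ limit theorem for
\eqref{Ising}. There the wall has overhangs, its energy is a nonlinear function
of all the couplings in the plane, and averaging over the disorder changes its
law.

This paper proves the weak universality conjecture for the domain wall in
\eqref{Ising}, in the Potts models, and in all random-cluster models with
$q\geq1$. For an absolute $\delta>0$ and all $\ve\leq N^{\delta-1/4}$, we show
that the free energy and the shape of the wall are asymptotically those of the
polymer associated with \eqref{SHE} at time $T=\mathrm{const}\cdot\ve^4N$. The
time $T$ can grow as a power of $N$, and when $T\to\infty$,
\begin{equation}\label{TW}
\frac{\log Z_N-\log\bE Z_N+T/24}{(T/2)^{1/3}}
\ \Longrightarrow\ \text{the GUE Tracy-Widom law}.
\end{equation}
The wall then has height of order $\ve^{2/3}N^{2/3}$, so that both exponents of
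Huse and Henley appear. The case of fixed $\ve$ remains open.

The main estimate follows the method of Kim and Lototsky \cite{KL} for the
Wick-Anderson equation with time-independent noise. They bound the $n$-th chaos
by an integral over a time simplex, which produces a Gamma function that beats
every geometric weight. They then obtain regularity by placing the increment on
the outermost heat kernel alone. We apply both steps to the overlap of two
independent walls, with the John-Nirenberg inequality in place of
hypercontractivity. An interpolation in the manner of Kahane \cite{Kahane} and
Lindeberg converts the overlap estimate into a comparison of free energies. The
principle that the overlap determines the limit is familiar from Gaussian
multiplicative chaos \cite{Shamov,QRV}.

Section \ref{sec:Pure} reviews the model without disorder. Section
\ref{sec:Weight} describes how the weight of a wall depends on the disorder, and
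Section \ref{sec:Ann} couples the annealed wall with a Brownian bridge. Section
\ref{sec:Cont} presents the benchmark model. The overlap is estimated in Section
\ref{sec:Overlap}, and the main results are in Section \ref{sec:Main}. Section
\ref{sec:FD} lists some remaining questions.

Throughout, $\bE$ is the expectation over the disorder, $|\cC|$ is the number of
vertices of a graph $\cC$, and $z_N=(N,0)$. The edge $e=(n,y,i)$ of $\bZ^2$ joins
$(n,y)$ to $(n+1,y)$ if $i=1$ and to $(n,y+1)$ if $i=2$; the box of radius
$\varrho$ around $(n,y)$ is $\Lambda(e,\varrho)$. For a measure $Q$, we write
$Q(f)=\int f\,dQ$. Positive constants $C,c$ depend only on the model, and $N$ is
large.

\section{The Pure Model}
\label{sec:Pure}

Fix $q\geq1$ and a smooth positive function $v$, defined near $0$, with
$$
v(0)<\sqrt q,\qquad v'(0)\neq0.
$$
For $x=(x_e)$ with small supremum norm, let $\phi_x$ be the
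{\tt random-cluster measure} on $\bZ^2$. This is the infinite-volume limit of
the probability measures on $\eta\in\{0,1\}^{\rm edges}$ proportional to
$q^{k(\eta)}\prod_ev(x_e)^{\eta_e}$, where $k(\eta)$ counts the open clusters.
Write $\phi=\phi_0$, let $\cC_0$ be the open cluster of the origin, and put
\begin{equation}\label{ZN}
Z_N=\phi_{\ve\omega}(0\con z_N),
\end{equation}
with $\omega$ as in \eqref{Ising}.

To relate \eqref{ZN} to domain walls, take an integer $q\geq2$ and place spins
$s\in\bZ/q\bZ$ on the faces of $\bZ^2$, with bond weights
$\exp(2J_e1_{\{s=s'\}})$ and a constant boundary condition. Across the segment
$[0,z_N]$, replace $s=s'$ by $s=s'+1$. In the Fortuin-Kasteleyn expansion, this
change removes exactly the configurations with a circuit separating $0$ from
$z_N$. By planar duality, the ratio of the partition functions is \eqref{ZN} with
$$
v(x)=\frac{q}{e^{2(J+x)}-1},
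$$
and the wall is represented by $\cC_0$ conditioned on $0\con z_N$. The condition
$v(0)<\sqrt q$ says that the temperature is below the critical one \cite{BDC}.
Model \eqref{Ising} is the case $q=2$.

\begin{proposition}\label{prop:mix}
Fix $v_+\in(v(0),\sqrt q)$. Uniformly over random-cluster measures with edge
weights in $[0,v_+]$, the following holds.
\begin{enumerate}
\item The event $|\cC_0|\geq n$ has probability at most $Ce^{-cn}$.
\item If two families of weights agree on $\Lambda(e,\varrho)$, then the two laws
of $\eta$ on $\Lambda(e,\varrho/2)$ are within $Ce^{-c\varrho}$ in total
variation, even after conditioning on edges outside $\Lambda(e,\varrho)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite{BDC,DRT} and monotonicity in the weights, the center of a wired box of
radius $\varrho$ is connected to the boundary with probability at most
$Ce^{-c\varrho}$. This implies (1); see \cite[Section 5.6]{Grimmett}. Both laws in
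(2) lie stochastically between the free and the wired measure of the box. These
two measures can be coupled to agree off the wired cluster of the boundary, which
gives (2).
\end{proof}

Let $\cY=\{(n,y):|y|\leq c_*n\}$ be a cone. Consider finite connected subgraphs
$\gamma$ of $\bZ^2$ with an initial vertex $z$ and a final vertex $z'$, up to
translation, and let $D(\gamma)=(D_1,D_2)=z'-z$. Call $\gamma$ a {\tt left piece}
if $\gamma\subset z'-\cY$, a {\tt right piece} if $\gamma\subset z+\cY$, and an
{\tt inner piece} if both inclusions hold and $z\neq z'$. A {\tt chain} is a
sequence $(\gamma_L,\gamma_1,\ldots,\gamma_M,\gamma_R)$ consisting of a left piece,
inner pieces, and a right piece. Gluing them end to end, starting at the origin,
gives a graph $\cC$. The gluing points are the {\tt junctions}.

We use Ornstein-Zernike theory \cite{CIV} in the form with independent pieces,
due to Ott and Velenik \cite[Section 4 and Appendix C]{OV}; see also \cite{IOVW}.

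\begin{theorem}\label{th:OZ}
Let $\tau=-\lim N^{-1}\log\phi(0\con z_N)$. There exist $c_*>0$, nonzero finite
measures $p_L,p_R$ on left and right pieces, and a probability measure $p$ on inner
pieces, with the following properties.
\begin{enumerate}
\item $|D|$ has exponential tails under $p_L$, $p$, and $p_R$. Under $p$, the law
of $D$ is aperiodic on $\bZ^2$ and has mean $(\mu,0)$.
\item Let $\nu_N$ be the restriction of $\sum_Mp_L\otimes p^{\otimes M}\otimes p_R$
to the set $\cD$ of chains ending at $z_N$. Then
$$
\sum_{\cC\ni0,z_N}\big|e^{\tau N}\phi(\cC_0=\cC)-\nu_N(\cC)\big|\leq Ce^{-cN},
$$
where $\nu_N(\cC)$ is the mass of the chains that glue to $\cC$.
\end{enumerate}
\end{theorem}

Put $\sigma^2=p(D_2^2)/\mu$, and let $\hker(n,\cdot)$ be the centered normal density
with variance $\sigma^2n$. Let $U(z)$ be the probability that the random walk with
steps $D$, distributed according to $p$, visits $z$.

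\begin{proposition}\label{prop:ren}
Uniformly in $n\geq1$ and $y\in\bZ$,
\begin{equation}\label{ren}
U(n,y)=\mu^{-1}\hker(n,y)+O(n^{-3/4}).
\end{equation}
The volume $|\gamma|$ has exponential tails under $p_L$, $p$, and $p_R$.
\end{proposition}

\begin{proof}
By the local limit theorem, the law of the walk after $j$ steps is within
$Cj^{-3/2}$ of the corresponding Gaussian density. Sum over
$|j\mu-n|\leq n^{3/5}$; the other $j$ contribute $O(e^{-n^c})$. Replacing $j$ by
$n/\mu$ in the covariance costs $O(n^{-7/5})$ per term. What remains is a Riemann
sum for the integral of the density over the first coordinate, and \eqref{ren}
follows.

Let $\kappa>0$ be small. If $|z|\leq2\kappa N$, then
$U(z_N-z)\geq cN^{-1/2}e^{-C\kappa N}$: prescribe $O(|z|)$ steps to bring the ordinate
within $O(1)$ of its target, and then use \eqref{ren}. Fix $\gamma_L,\gamma_R$ of
positive mass, and consider the chains whose first inner piece is large. By Theorem
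\ref{th:OZ},
$$
cN^{-1/2}e^{-C\kappa N}\,p\big(|\gamma|\geq n,\ |D|\leq\kappa N\big)
\leq e^{\tau N}\phi(|\cC_0|\geq n)+Ce^{-cN}.
$$
Take $N=\lfloor\kappa n\rfloor$. For small $\kappa$, Proposition \ref{prop:mix} shows
that the probability on the left is exponentially small in $n$. So is
$p(|D|>\kappa N)$. For $p_L$ or $p_R$, let the end piece be the large one.
\end{proof}

\section{The Weight of a Cluster}
\label{sec:Weight}

For a subgraph $\cC$ of $\bZ^2$, let $\phi_x^{\cC}$ be the following law. The edges
of $\cC$ are open, the other edges touching $\cC$ are closed, and the remaining
edges follow the random-cluster measure of the remaining graph. Define
$$
a_{\cC}(e)=(\log v)'(0)\,\big(\phi^{\cC}(\eta_e)-\phi(\eta_e)\big).
$$
For finite connected $\cC$, define also
$$
F_{\cC}(x)=\log\frac{\phi_x(\cC\text{ is an open cluster})}
{\phi(\cC\text{ is an open cluster})},
$$
$$
A(\cC)=\log\bE e^{F_{\cC}(\ve\omega)},\qquad
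\Phi_{\cC}=e^{F_{\cC}(\ve\omega)-A(\cC)},
$$
and put $F_\emptyset=0$. The variable $\Phi_{\cC}$ has mean one and plays the role of
a Wick exponential.

\begin{proposition}\label{prop:loc}
We have $\partial_eF_{\cC}(0)=a_{\cC}(e)$. If $\cC$ and $\cC'$ coincide in
$\Lambda(e,\varrho)$, then $|a_{\cC}(e)-a_{\cC'}(e)|\leq Ce^{-c\varrho}$. If, in
addition, each of them is finite and connected, or empty, then, for small $x$ and
every edge $e'$,
\begin{equation}\label{loc}
|\partial_e(F_{\cC}-F_{\cC'})|
+e^{c|e-e'|}\,|\partial_e\partial_{e'}(F_{\cC}-F_{\cC'})|\leq Ce^{-c\varrho}.
\end{equation}
\end{proposition}

\begin{proof}
Work in a finite box, with the variables $\log v(x_e)$. By the domain Markov
property, the first derivatives of $F_{\cC}$ are
$\phi_x^{\cC}(\eta_e)-\phi_x(\eta_e)$. The second derivatives are the differences
between the covariances of $\eta_e,\eta_{e'}$ under the same two measures.
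Proposition \ref{prop:mix}(2) gives the bounds on $a$ and on the first derivatives,
and also the bound on the second derivatives when $|e-e'|\leq\varrho/3$. Otherwise,
use the fact that each covariance is at most $Ce^{-c|e-e'|}$, by the same
proposition. The bounds are uniform in the box, so they pass to the limit, and the
smooth change of variables preserves them.
\end{proof}

With a small $c_0>0$, put $\kappa_{\cC}(e)=\exp(-c_0\,{\rm dist}(e,\cC))$. By
comparison with the empty graph, $|a_{\cC}|\leq C\kappa_{\cC}$. The {\tt overlap} and
the {\tt absolute overlap} of two clusters are
$$
(a_{\cC},a_{\cC'})=\sum_ea_{\cC}(e)a_{\cC'}(e),\qquad
R(\cC,\cC')=\sum_e\kappa_{\cC}(e)\kappa_{\cC'}(e).
$$
For a set $E$ of edges, let $\Phi_{\cC}^E=\bE(\Phi_{\cC}\mid\omega_e,\,e\in E)$.

\begin{proposition}\label{prop:edge}
Uniformly in $\omega$, $E$, and $e\notin E$,
\begin{equation}\label{edge}
\Phi_{\cC}^{E\cup e}=\Phi_{\cC}^E\,(1+X_{\cC,e}),\qquad
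X_{\cC,e}=\ve a_{\cC}(e)\omega_e+O\big(\ve^2\kappa_{\cC}(e)\big),
\end{equation}
and the average of $X_{\cC,e}$ over $\omega_e$ is zero. Moreover,
\begin{equation}\label{pair}
\big|\log\bE\big(\Phi_{\cC}^E\Phi_{\cC'}^E\big)\big|\leq C\ve^2R(\cC,\cC').
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{loc}, $\partial_eF_{\cC}(x)=a_{\cC}(e)+O(\ve\kappa_{\cC}(e))$ whenever
$\|x\|_\infty\leq C\ve$. If $\bE_e$ averages over $\omega_e$ only, it follows that
$$
\Phi_{\cC}=(\bE_e\Phi_{\cC})\big(1+\ve a_{\cC}(e)\omega_e+O(\ve^2\kappa_{\cC}(e))\big).
$$
Conditioning on the variables in $E\cup e$ gives \eqref{edge}, and
$\bE_eX_{\cC,e}=0$ by the tower property. For \eqref{pair}, reveal the edges of $E$
one at a time. Each step multiplies the conditional mean of the product by
$1+\bE_e(X_{\cC,e}X_{\cC',e})=1+O(\ve^2\kappa_{\cC}(e)\kappa_{\cC'}(e))$.
\end{proof}

\begin{proposition}\label{prop:add}
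We have $|A(\cC)|\leq C\ve^2|\cC|$. If $z\in\cC\subset z-\cY$ and
$z\in\cC'\subset z+\cY$, then
\begin{equation}\label{add}
|A(\cC\cup\cC')-A(\cC)-A(\cC')|\leq C\ve^2.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{loc}, $F_{\cC}(\ve\omega)=\ve\sum_ea_{\cC}(e)\omega_e+O(\ve^2|\cC|)$ and
$\sum_ea_{\cC}^2(e)\leq C|\cC|$. This gives the first bound.

Every edge $e$ is at distance at least $c|e-z|-C$ from one of the two cones. Hence
$R(\cC,\cC')\leq C$, and \eqref{loc} implies
$$
\Xi:=(F_{\cC\cup\cC'}-F_{\cC}-F_{\cC'})(\ve\omega)
=\ve\sum_el_e\omega_e+O(\ve^2),\qquad\sum_e|l_e|\leq C,
$$
with non-random $l_e$. Let $\tilde\bE$ be the expectation tilted by
$\Phi_{\cC}\Phi_{\cC'}$. The tilt changes the conditional law of each $\omega_e$ by a
factor $1+O(\ve)$, so $\tilde\bE\omega_e=O(\ve)$ and $\tilde\bE e^{\Xi}=1+O(\ve^2)$.
The difference in \eqref{add} equals
$\log\tilde\bE e^{\Xi}+\log\bE(\Phi_{\cC}\Phi_{\cC'})$, and \eqref{pair} completes
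the proof.
\end{proof}

\section{The Annealed Cluster}
\label{sec:Ann}

This section shows that, after averaging over the disorder, the wall is close to a
Brownian bridge outside an event of stretched exponentially small probability.

Let $b>0$ be a small absolute constant, to be fixed in Section \ref{sec:Main}. From
now on,
\begin{equation}\label{par}
r=\lfloor N^b\rfloor,\qquad L=\sqrt r,\qquad\delta=b/10,\qquad
0\leq\ve\leq N^{\delta-1/4}.
\end{equation}
In particular, $\ve^4N+\log N=o(L)$. We write $r^{O(1)}$ for a power of $r$ whose
exponent is absolute and does not depend on $b$.

The {\tt annealed measure} $Q$ is the probability measure on chains proportional to
$e^{A(\cC)}\nu_N$. Let $P_M$ be the normalization of
$p_L\otimes p^{\otimes M}\otimes p_R$. Since $D_1\geq1$ for inner pieces, $M\leq N$
on $\cD$.

\begin{proposition}\label{prop:Q}
We have
\begin{equation}\label{TV}
\sum_{\cC\ni0,z_N}\bE\left|\frac{\phi_{\ve\omega}(\cC_0=\cC)}{\bE Z_N}
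-Q(\cC)\Phi_{\cC}\right|\leq e^{-cN}.
\end{equation}
For non-negative functions $f$ of one chain and of two chains, respectively,
\begin{equation}\label{transfer}
\begin{split}
Q(f)&\leq e^{L}\max_M\big(P_M(f^41_{\cD})\big)^{1/4},\\
Q^{\otimes2}(f)&\leq e^{2L}\max_{M,M'}
\big(P_M\otimes P_{M'}(f^41_{\cD\times\cD})\big)^{1/4}.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Let $A_M=P_M(A)$ and $M_0=\lfloor N/\mu\rfloor$. By Proposition \ref{prop:add} and
translation invariance, inserting or deleting a piece $\gamma$ changes $A$ by at most
$C\ve^2|\gamma|$. Therefore $|A_M-A_{M_0}|\leq C\ve^2|M-M_0|$. Also, when the pieces are
revealed one by one under $P_M$, the martingale differences of $A$ are bounded by
$C\ve^2|\gamma_j|$. The volumes have exponential tails, so
\begin{equation}\label{Aexp}
P_M\big(e^{\theta(A-A_M)}\big)\leq e^{C\ve^4N},\qquad|\theta|\leq2,\ M\leq N.
\end{equation}
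Bernstein's inequality and the local limit theorem give
\begin{equation}\label{pin}
P_M(\cD)\leq Ce^{-c(M-M_0)^2/N},\qquad P_{M_0}(\cD)\geq c/N.
\end{equation}
By \eqref{Aexp}, $A\geq A_{M_0}-C\ve^4N-2\log N$ outside an event of
$P_{M_0}$-probability $N^{-2}$. Consequently,
\begin{equation}\label{low}
\nu_N(e^A)\geq cN^{-3}e^{A_{M_0}-C\ve^4N}.
\end{equation}
On the other hand, by H\"older's inequality with exponents $2,4,4$,
$$
\nu_N(fe^A)\leq Ce^{A_{M_0}+C\ve^4N}\sum_{M\leq N}
e^{C\ve^2|M-M_0|-c(M-M_0)^2/N}\big(P_M(f^41_{\cD})\big)^{1/4}.
$$
The exponential inside the sum is at most $e^{C\ve^4N}$. Dividing by \eqref{low}, we
get the first bound in \eqref{transfer}. The same computation on the product space
gives the second.

For \eqref{TV}, write $\phi_{\ve\omega}(\cC_0=\cC)=\phi(\cC_0=\cC)e^{A(\cC)}\Phi_{\cC}$.
The bound in Theorem \ref{th:OZ}(2) remains true, with a smaller $c$, after each term
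is multiplied by $e^{A(\cC)}\leq e^{C\ve^2|\cC|}$. Indeed, this factor is $e^{o(N)}$
when $|\cC|\leq C_1N$. If $C_1$ is large and $n\geq C_1N$, then both measures give mass
at most $e^{-cn}$ to $|\cC|\geq n$, by Propositions \ref{prop:mix} and \ref{prop:ren}.
Since \eqref{low} implies $\nu_N(e^A)\geq e^{-o(N)}$, normalization gives \eqref{TV}.
\end{proof}

Let $\mathbf W$ be the law of the standard Brownian bridge $B$ on $[0,1]$.

\begin{theorem}\label{th:couple}
There exist a probability measure $Q'$ with $dQ'/dQ=1+o(1)$ uniformly, and a measure
$\Pi$ on pairs {\rm(chain, $B$)}, with the following properties.
\begin{enumerate}
\item The marginals of $\Pi$ are dominated by $2Q$ and $\mathbf W$, and are within
$e^{-cr}$ of $Q'$ and $\mathbf W$ in total variation.
\item $\Pi$-almost everywhere, all pieces have at most $r$ vertices, and
\begin{equation}\label{close}
\left|\frac{y}{\sigma\sqrt N}-B(t)\right|\leq Cr^2N^{-1/32}
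\end{equation}
for all $(n,y)\in\cC$ and $t\in[0,1]$ with $|n-Nt|\leq2r$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $k=\lfloor N^{1/4}\rfloor$. Cut a chain into the left piece, $k$ blocks of
$m=\lfloor M/k\rfloor$ inner pieces, and the remainder. Define $Q'$ in the same way as
$Q$, with $A(\cC)$ replaced by the sum of the values of $A$ on these parts. By
\eqref{add}, $dQ'/dQ=1+O(k\ve^2)$. Under $Q'$, given $M$, the blocks are exchangeable.

Let $\zeta_i$ be the vertical displacement of block $i$, divided by
$\sigma\sqrt{\mu m}$. Consider the event $\cG$ on which
\begin{itemize}
\item $|M-M_0|\leq r\sqrt N$, and all pieces have at most $r$ vertices;
\item inside each block, all partial sums of $D(\gamma_j)-(\mu,0)$ have norm at most
$r\sqrt m$;
\item the empirical distribution function of $\zeta_1,\ldots,\zeta_k$ is uniformly
within $k^{-1/4}$ of the standard normal one.
\end{itemize}
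By \eqref{pin}, Proposition \ref{prop:ren}, and the inequalities of Bernstein,
Berry-Esseen, and Dvoretzky-Kiefer-Wolfowitz, $P_M(\cD\setminus\cG)\leq e^{-cr}$ for all
$M$. Then \eqref{transfer} gives $Q'(\cG^c)\leq e^{-cr}$. The event $\cG$ is symmetric in
the blocks, so the $\zeta_i$ are exchangeable under $Q'(\,\cdot\mid\cG)$.

Sample a chain from $Q'(\,\cdot\mid\cG)$ and, independently, $k$ iid standard normal
variables. Label the latter $g_1,\ldots,g_k$ so that they have the same ranks as
$\zeta_1,\ldots,\zeta_k$, with ties broken at random. The permutation of ranks is
uniform and independent of both sets of order statistics. Hence the $g_i$ are again iid
standard normal, and there is a Brownian bridge $B$ with
$$
B(j/k)=k^{-1/2}\sum_{i\leq j}(g_i-\bar g),
$$
where the bar denotes the sample mean.

Outside an event of probability $e^{-cr}$, we have $\max|g_i|\leq r$, and the empirical
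distribution function of the $g_i$ is within $k^{-1/4}$ of the normal one. Because the
matching is monotone, $k^{-1}\sum|\zeta_i-g_i|$ is the $L_1$ distance between the two
empirical distribution functions, which is at most $Crk^{-1/4}$. Thus
$$
\max_i|\zeta_i-g_i|\leq Cr,\qquad\sum_i(\zeta_i-g_i)^2\leq Cr^2k^{3/4}.
$$
Given the order statistics, these differences appear in uniformly random order.
Bernstein's inequality holds for sampling without replacement
\cite[Theorem 4]{Hoeffding}. So, outside another event of probability $e^{-cr}$,
$$
\max_j\Big|k^{-1/2}\sum_{i\leq j}(\zeta_i-\bar\zeta)-B(j/k)\Big|\leq r^2k^{-1/8},
$$
and $B$ oscillates by at most $rk^{-1/2}$ on every interval of length $1/k$.

On $\cG\cap\cD$, the two end parts have $O(kr)$ vertices, which implies
$|\sum\zeta_i|\leq Ckr/\sqrt m$. A vertex $(n,y)$ of block $j$ therefore satisfies
$$
\Big|\frac nN-\frac jk\Big|\leq\frac Ck,\qquad
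\Big|\frac y{\sigma\sqrt N}-k^{-1/2}\sum_{i\leq j}(\zeta_i-\bar\zeta)\Big|
\leq Cr^2k^{-1/2}.
$$
The same holds for the end parts, with $j=0$ and $j=k$. This proves \eqref{close}. Take
$\Pi$ to be the joint law of the chain and $B$, restricted to the complement of the
exceptional events.
\end{proof}

\section{The Continuum Polymer}
\label{sec:Cont}

Here we describe the model with which the wall will be compared. Mollify $\dot W$ in
space so that its spatial covariance is a smooth probability density $\rho_\vartheta$
supported in $[-\vartheta,\vartheta]$. For $\beta\geq0$, the Gaussian field
$V(B)=\beta\int_0^1\dot W^\vartheta(t,B(t))\,dt$ has covariance
\begin{equation}\label{K}
K(B,B')=\beta^2\int_{\bR}\rho_\vartheta(y)\,\lt^y\,dy,
\end{equation}
where $\lt^y$ is the occupation density of $B-B'$. For bounded measurable $f$, the limit
\begin{equation}\label{cZ}
\cZ(f)=\lim_{\vartheta\to0}\int f(B)\,e^{V(B)-K(B,B)/2}\,\mathbf W(dB)
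\end{equation}
exists in mean square. Put $T=\beta^4$. By Brownian scaling, $\cZ(1)$ has the law of
$\sqrt{2\pi T}\,u(T,0)$, where $u$ solves \eqref{SHE}. It is positive and mean-square
continuous in $\beta$. The random measure $\cZ(\cdot)/\cZ(1)$ describes
$T^{-1/2}S_T(T\,\cdot)$, where $S_T$ is the point-to-point {\tt continuum directed
polymer} of length $T$. See \cite{BC,ACQ,AKQ2} for these facts.

We need two results about large $T$.

\begin{theorem}\label{th:known}
Let $T\to\infty$.
\begin{enumerate}
\item {\rm\cite{ACQ}} The variable $(\log\cZ(1)+T/24)/(T/2)^{1/3}$ converges in
distribution to the GUE Tracy-Widom law.
\item {\rm\cite{DZ}} Averaged over the noise, the laws of $T^{-2/3}S_T(T\,\cdot)$ are
tight in $C([0,1])$. For each $t\in(0,1)$, the value at $t$ converges to a non-degenerate
law, which is a marginal of a geodesic in the directed landscape.
\end{enumerate}
\end{theorem}

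\begin{proposition}\label{prop:lt}
Under $\mathbf W^{\otimes2}$, for $\ell\geq2$ and $|y|\leq1$,
$$
\|\lt^y\|_{L_\ell}\leq C\sqrt\ell,\qquad
\|\lt^y-\lt^0\|_{L_\ell}\leq C\ell\,|y|^{1/2}.
$$
\end{proposition}

\begin{proof}
On $[0,1/2]$, and on $[1/2,1]$ after time reversal, the law of a bridge has a bounded
density with respect to that of a Brownian motion. For a Brownian motion, the first bound
follows from Tanaka's formula. The same formula represents $\lt^y-\lt^0$, up to $O(|y|)$,
as a martingale with bracket at most $C|\int_0^y\lt^{y'}dy'|$. Apply the
Burkholder-Davis-Gundy inequality, whose constant is $O(\sqrt\ell)$.
\end{proof}

\section{Regularity of the Overlap}
\label{sec:Overlap}

This section shows that the microscopic overlap of two walls is determined by their
macroscopic shapes.

Take a two-sided infinite chain of pieces with law $p$, with the junction abscissas
forming a stationary renewal process. Let $\cC$ be its graph, and let $\alpha_i$, $i=1,2$,
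be the mean of the column sum $\sum_ya_{\cC}(0,y,i)$. The mean is finite because
$|a_{\cC}|\leq C\kappa_{\cC}$ and the pieces have exponential tails. Put
$|\alpha|^2=\alpha_1^2+\alpha_2^2$.

Let $\mathbf P$, with expectation $\mathbf E$, be the law of two independent one-sided
infinite chains. Each begins with a fixed left piece having at most $r$ vertices and
continues with iid pieces of law $p(\,\cdot\mid|\gamma|\leq r)$. All bounds below are
uniform in the two left pieces, and primes refer to the second chain. Define
\begin{itemize}
\item $Y_n$, the ordinate of the first junction with abscissa at least $n$;
\item $\cF_n$, the sigma-algebra generated by both chains up to these junctions;
\item $\tilde a(e)=a_{\cC\cap\Lambda(e,r)}(e)$, so that
$|\tilde a-a_{\cC}|\leq Ce^{-cr}$;
\item $\cN=\{n:4r\leq n\leq N-4r\}$.
\end{itemize}
The variable $\tilde a(n,y,i)$ is bounded and $\cF_{n+r+1}$-measurable, and it vanishes
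unless $|y-Y_n|\leq Cr$.

For a chain in the support of $\Pi$ and $n\in\cN$, neither $Y_n$ nor $\tilde a(n,\cdot)$
changes when the right piece is replaced by an infinite continuation. By \eqref{transfer},
every function $f\geq0$ of these variables satisfies
\begin{equation}\label{transfer2}
\Pi^{\otimes2}(f)\leq4e^{2L}\sup\,(\mathbf Ef^4)^{1/4},
\end{equation}
where the supremum is over the left pieces.

\begin{proposition}\label{prop:kernel}
For $n\in\cN$, $1\leq s\leq n$, and $y\in\bZ$,
\begin{align*}
\big|\mathbf E(\tilde a(n,y,i)\mid\cF_{n-s})-\alpha_i\hker(s,y-Y_{n-s})\big|
&\leq r^{O(1)}s^{-3/4},\\
\big|\mathbf P(Y_n=y\mid\cF_{n-s})-\hker(s,y-Y_{n-s})\big|&\leq r^{O(1)}s^{-3/4}.
\end{align*}
\end{proposition}

\begin{proof}
There is nothing to prove if $s\leq8r$. Otherwise, let $z_0$ be the first junction with
abscissa at least $n-s$, and decompose according to the last junction $z$ with abscissa
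less than $n-r$. The pieces before $z$ do not affect $\tilde a(n,y,i)$, so
$$
\mathbf E(\tilde a(n,y,i)\mid\cF_{n-s})=\sum_zU_r(z-z_0)\,k_i\big((n,y)-z\big).
$$
Here $U_r$ is the analog of $U$ for the conditioned pieces. The number $k_i(n',y')$ is the
mean of $\tilde a(n',y',i)1_{\{0<n'-r\leq D_1(\gamma_1)\}}$ for a chain of such pieces
starting at the origin. The function $k_i$ is bounded and supported in a ball of radius
$Cr$.

Removing the conditioning from the first $N$ pieces changes probabilities by $O(e^{-cr})$.
Hence \eqref{ren} gives
$$
U_r(z-z_0)=\mu^{-1}\hker(s,y-Y_{n-s})+O(rs^{-3/4})
$$
for all relevant $z$. In the stationary chain, each abscissa carries a junction with
probability $1/\mu$. The same decomposition, applied to that chain, shows that
$\mu^{-1}\sum k_i=\alpha_i+O(e^{-cr})$. This proves the first bound. For the second,
replace $\tilde a(n,y,i)$ by $1_{\{Y_n=y\}}$, whose sum over $y$ is one.
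\end{proof}

For $w>0$, let $\chi_w(y)=w^{-1}(1-|y|/w)_+$. We take $w=\lfloor N^{49/100}\rfloor$.

\begin{theorem}\label{th:overlap}
For $0\leq\theta\leq N^{-1/4}$,
\begin{equation}\label{expR}
\Pi^{\otimes2}\big(e^{\theta R}\big)\leq\exp\big(r^{O(1)}(1+\theta^2N)\big).
\end{equation}
For $\lambda\geq1$, outside a set of $\Pi^{\otimes2}$-measure $Ce^{2L-c\lambda}$,
\begin{equation}\label{reg}
\Big|(a_{\cC},a_{\cC'})-|\alpha|^2\sum_{n\in\cN}\chi_w(Y_n-Y_n')\Big|
\leq\lambda\,r^{O(1)}N^{1/2-1/400}.
\end{equation}
\end{theorem}

\begin{proof}
Let $I$ be the number of $n\in\cN$ with $|Y_n-Y_n'|\leq Cr$. We have
$R\leq C\sum_{z\in\cC,z'\in\cC'}e^{-c|z-z'|}$, and every column contains at most $2r$
vertices of $\cC$. Separating the pairs with $|z-z'|\leq r$ gives $R\leq Cr^3(r+I)$. By
Proposition \ref{prop:kernel},
\begin{equation}\label{near}
\mathbf P(|Y_n-Y_n'|\leq Cr\mid\cF_{n-s})\leq r^{O(1)}s^{-1/2}.
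\end{equation}
Expand $(1+\theta')^I$ over ordered tuples of columns, apply \eqref{near} starting from the
last column, and bound the resulting sum by an integral. With $\theta''=r^{O(1)}\theta'$ and
$s_0=0$,
\begin{equation}\label{simplex}
\begin{split}
\mathbf E(1+\theta')^I
&\leq\sum_{j\geq0}(\theta'')^j\int_{0<s_1<\cdots<s_j<N}\
\prod_{l=1}^j(s_l-s_{l-1})^{-1/2}\,ds_1\cdots ds_j\\
&=\sum_{j\geq0}\frac{(\theta''\sqrt{\pi N})^j}{\Gamma(1+j/2)}
\leq2e^{\pi(\theta'')^2N}.
\end{split}
\end{equation}
Take $\theta'=e^{4Cr^3\theta}-1=O(r^3\theta)$ and use \eqref{transfer2} to get \eqref{expR}.

Up to an error $r^{O(1)}$, the difference in \eqref{reg} is $\sum_{n\in\cN}\xi_n$, where
$$
\xi_n=\sum_{y,i}\tilde a(n,y,i)\,\tilde a'(n,y,i)-|\alpha|^2\chi_w(Y_n-Y_n').
$$
By Proposition \ref{prop:kernel},
\begin{equation}\label{inner}
|\xi_n|\leq Cr,\qquad\mathbf E(|\xi_n|\mid\cF_{n-s})\leq r^{O(1)}s^{-1/2}.
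\end{equation}
Without the absolute value there is a gain. Put
$$
\psi(d)=\sum_y\hker(s,y+d-Y_{n-s})\,\hker(s,y-Y'_{n-s}).
$$
The two chains are independent given $\cF_{n-s}$, and $\sum_y|\tilde a(n,y,i)|\leq Cr$.
Proposition \ref{prop:kernel} therefore shows that, up to $r^{O(1)}s^{-3/4}$,
$$
\mathbf E(\xi_n\mid\cF_{n-s})=|\alpha|^2\sum_{d\in\bZ}\chi_w(d)\big(\psi(0)-\psi(d)\big);
$$
we have used $\sum_d\chi_w(d)=1$. Since
$|\psi(d)-\psi(0)|\leq C\min(s^{-1/2},|d|/s)\leq C|d|^{1/2}s^{-3/4}$,
\begin{equation}\label{outer}
|\mathbf E(\xi_n\mid\cF_{n-s})|\leq r^{O(1)}w^{1/2}s^{-3/4}.
\end{equation}

The sequence $\xi_n$ is adapted to $\cF_n^*=\cF_{n+r+1}$, and the shift by $r+1$ costs only a
factor $r^{O(1)}$ in \eqref{inner} and \eqref{outer}. Expand the square, and use
\eqref{outer} for the later column and \eqref{inner} for the earlier one. For every
$n_0\geq0$,
\begin{align*}
\mathbf E\Big(\Big(\sum_{n>n_0}\xi_n\Big)^2\,\Big|\,\cF_{n_0}^*\Big)
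&\leq r^{O(1)}w^{1/2}\sum_{n_0<n\leq n'\leq N}(n-n_0)^{-1/2}(1+n'-n)^{-3/4}\\
&\leq r^{O(1)}N^{1-1/200}.
\end{align*}
Together with $|\xi_n|\leq Cr$, this bounds both the initial value and the BMO norm of the
martingale $\mathbf E(\sum_n\xi_n\mid\cF^*_{n_0})$, $n_0\geq0$, by $r^{O(1)}N^{1/2-1/400}$.
By the John-Nirenberg inequality \cite{Garsia}, $|\sum_n\xi_n|$ exceeds $\lambda$ times this
bound with $\mathbf P$-probability at most $Ce^{-c\lambda}$. Now \eqref{reg} follows from
\eqref{transfer2}.
\end{proof}

\begin{remark}
Consider the linearized partition function $\Pi\big(\prod_e(1+\ve a_{\cC}(e)\omega_e)\big)$.
If the squared norm of its $j$-th chaos is given the weight $x^j$, then the sum over $j$ is at
most $\Pi^{\otimes2}(e^{Cx\ve^2R})$. Thus \eqref{simplex} corresponds to the weighted chaos
bound in \cite[Section 4]{KL}, and \eqref{outer} to the increment bounds in
\cite[Sections 6 and 7]{KL}.
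\end{remark}

It remains to check that the effective disorder does not vanish.

\begin{proposition}\label{prop:alpha}
We have $\alpha_1+\alpha_2\neq0$.
\end{proposition}

\begin{proof}
Take $\ve=0$, and group the terms of $\sum_{n\in\cN}\sum_y\tilde a(n,y,i)$ according to the
piece that covers column $n$. Apart from end effects, the groups form a stationary
$Cr$-dependent sequence, bounded by $r^{O(1)}$, with mean $\mu\alpha_i+O(e^{-cr})$. By
Hoeffding's inequality, \eqref{pin}, and Proposition \ref{prop:Q},
$$
\sum_{n,y}a_{\cC_0}(n,y,i)=\alpha_iN+o(N)
$$
with $\phi(\,\cdot\mid0\con z_N)$-probability tending to one. The sum is at most $C|\cC_0|$ in
absolute value, and $|\cC_0|/N$ has bounded conditional moments by Proposition \ref{prop:mix}.
Hence
\begin{equation}\label{LLN}
\alpha_i=\lim_{N\to\infty}\frac{(\log v)'(0)}N\sum_{e=(n,y,i)}
\big(\phi(\eta_e\mid0\con z_N)-\phi(\eta_e)\big).
\end{equation}

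We now use an argument from \cite{GP}, first in a large finite box. Let $H$ be the least number
of closed edges on a path from $0$ to $z_N$. The function $H+\sum_e\eta_e$ is increasing, and
$H=0$ on the event $0\con z_N$. By the FKG inequality,
$$
\sum_e\big(\phi(\eta_e\mid0\con z_N)-\phi(\eta_e)\big)\geq\phi(H).
$$
If $H=j$, then $0$ is joined to $z_N$ through $j+1$ distinct adjacent clusters. Given the earlier
clusters, the configuration outside them is dominated by $\phi$. Summing over the entry and exit
points gives $\phi(H=j)\leq C^{j+1}e^{-c(N-j)}$, and so $\phi(H)\geq cN$. The bound is uniform in
the box and passes to the limit by Proposition \ref{prop:mix}. Together with \eqref{LLN}, it gives
$|\alpha_1+\alpha_2|\geq c$.
\end{proof}

\section{Free Energy and Shape of the Interface}
\label{sec:Main}

Define
\begin{equation}\label{T}
\beta^2=\frac{|\alpha|^2}{\sigma}\,\ve^2\sqrt N,\qquad
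T=\beta^4=\frac{|\alpha|^4}{\sigma^2}\,\ve^4N.
\end{equation}
On the event $0\con z_N$, choose a vertex $(n,y_n)$ of $\cC_0$ in each column $0\leq n\leq N$, by
any fixed rule; for example, take the highest or the lowest one. The {\tt shape}
$h\in C([0,1])$ is the linear interpolation of $h(n/N)=y_n/(\sigma\sqrt N)$.

\begin{theorem}\label{th:main}
There is an absolute constant $\delta>0$ with the following property. Let $q$, $v$, and $\omega$ be
as in Section \ref{sec:Pure}, let $0<\ve=\ve_N\leq N^{\delta-1/4}$, and let $\cZ$ correspond to
\eqref{T}. Suppose that the functions $G_N:\bR^2\to\bR$ and their derivatives up to order three are
uniformly bounded, and that $f_N:C([0,1])\to[1,2]$ are $1$-Lipschitz. Then, as $N\to\infty$,
\begin{equation}\label{main}
\bE G_N\Big(\log\frac{Z_N}{\bE Z_N},\ \phi_{\ve\omega}\big(f_N(h)\mid0\con z_N\big)\Big)
-\bE G_N\Big(\log\cZ(1),\ \frac{\cZ(f_N)}{\cZ(1)}\Big)\to0.
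\end{equation}
\end{theorem}

\begin{proof}
Put $w'=w/(\sigma\sqrt N)\asymp N^{-1/100}$. Choose $\vartheta\leq w'$ so small that the mean-square
error in \eqref{cZ} is at most $e^{-r}$ for $f=1$ and $f=f_N$. Take $\dot W$ independent of $\omega$.

{\em Step 1: the two overlaps agree.} Define
$$
\Delta=\big|\ve^2(a_{\cC},a_{\cC'})-K(B,B')\big|+\ve^3R(\cC,\cC').
$$
The function $\chi_w$ is $w^{-2}$-Lipschitz, so \eqref{close} implies
$$
\Big|\sum_{n\in\cN}\chi_w(Y_n-Y_n')-\frac{\sqrt N}{\sigma}\int\chi_{w'}(y)\,\lt^y\,dy\Big|
\leq Cr^2N^{1/2+1/50-1/32}.
$$
By Proposition \ref{prop:lt}, $|\int(\chi_{w'}-\rho_\vartheta)\lt^ydy|\leq\lambda N^{-1/200}$ outside
a set of measure $Ce^{-c\lambda}$. By \eqref{expR} with $\theta=N^{-1/2}$, we have
$R\leq\lambda\sqrt N$ outside a set of measure $\exp(r^{O(1)}-\lambda)$. Combining these facts with
\eqref{K}, \eqref{reg}, \eqref{T}, and $\ve^2\sqrt N\leq r$, we get
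$$
\Pi^{\otimes2}\big(\Delta>\lambda\,r^{O(1)}N^{-1/400}\big)\leq\exp(r^{O(1)}-c\lambda).
$$
Also, for every fixed $C$, \eqref{expR} and Proposition \ref{prop:lt} give
$$
\Pi^{\otimes2}\big(e^{C(\ve^2R+K)}\big)\leq\exp(r^{O(1)}).
$$
Take $\lambda$ to be a sufficiently high absolute power of $r$. Then fix $b$ in \eqref{par} so small
that $\lambda\,r^{O(1)}N^{-1/400}\leq N^{-1/500}$; this determines $\delta$. Since
$\Delta\leq C\ve^2R+K$, the Cauchy-Schwarz inequality gives, for every fixed $C$,
\begin{equation}\label{bad}
\Pi^{\otimes2}\big(\Delta\,e^{C\ve^2R+K}\,1_{\{\Delta>N^{-1/500}\}}\big)\leq e^{-r}.
\end{equation}

{\em Step 2: interpolation.} Assume for now that $G_N$ vanishes when its first argument is less than
$-L$. Put $H(z_0,z_1)=G_N(\log z_0,z_1/z_0)$. On the convex cone $0<z_0\leq z_1\leq2z_0$,
\begin{equation}\label{H}
|\nabla^jH|\leq Cz_0^{-j}\,1_{\{z_0\geq e^{-L}\}},\qquad j=2,3.
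\end{equation}
For $t\in[0,1]$, let the random set $E_t$ contain each edge independently with probability $t$; from
here on, $\bE$ also averages over $E_t$. With $f^0=1$ and $f^1=f_N$, define
$$
\Theta_t=\Phi_{\cC}^{E_t}\exp\Big(\sqrt{1-t}\,V(B)-\frac{1-t}2K(B,B)\Big),\qquad
z_i(t)=\Pi\big(f^i(B)\,\Theta_t\big).
$$
Let $\langle\cdot\rangle$ be the average over two independent samples from the probability measure
$\Theta_t\,d\Pi/z_0(t)$, and put
$$
\mathcal H=\frac{z_0^2(t)}2\sum_{i,j=0}^1\partial_i\partial_jH(z(t))\,f^i(B)f^j(B'),
\qquad\iota=1_{\{z_0(t)\geq e^{-L-1}\}}.
$$
By \eqref{H}, $|\mathcal H|\leq C\iota$.

The derivative of $\bE H(z(t))$ has two parts. By Gaussian integration by parts, the exponential
factor contributes $-\bE\langle\mathcal HK\rangle$. By Russo's formula, the set $E_t$ contributes
\begin{equation}\label{Russo}
\sum_e\bE\big(H(z^{e,+})-H(z^{e,-})\big),
\end{equation}
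where $z^{e,+}$ and $z^{e,-}$ are computed with $E_t\cup e$ and $E_t\setminus e$. Only finitely many
clusters occur under $\Pi$, and $\sum_e\kappa_{\cC}(e)<\infty$. So the series converges uniformly, and
the formula follows from its version for finitely many edges.

Expand the $e$-th term of \eqref{Russo} around $z^{e,-}$, using \eqref{edge}, and average over
$\omega_e$. The linear term vanishes. The quadratic term involves
$$
\bE_e(X_{\cC,e}X_{\cC',e})=\ve^2a_{\cC}(e)a_{\cC'}(e)+O\big(\ve^3\kappa_{\cC}(e)\kappa_{\cC'}(e)\big).
$$
Adding or removing $e$ changes every weight $\Theta_t$ by a factor $1+O(\ve)$. Hence, by \eqref{H} and
$\kappa_{\cC}\leq1$, the cubic remainder is at most
$C\ve^3\iota\,\langle\kappa_{\cC}(e)\kappa_{\cC'}(e)\rangle$. Replacing $E_t\setminus e$ by $E_t$ in the
quadratic term produces an error of the same size. After summation over $e$, \eqref{Russo} becomes
$$
\bE\big\langle\mathcal H\,\ve^2(a_{\cC},a_{\cC'})\big\rangle
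+O\big(\bE(\iota\,\langle\ve^3R\rangle)\big).
$$
By \eqref{pair}, $\bE(\Theta_t\Theta_t')\leq e^{C\ve^2R+K}$. Using \eqref{bad}, we conclude that
\begin{equation}\label{deriv}
\Big|\frac d{dt}\,\bE H(z(t))\Big|\leq C\,\bE\big(\iota\,\langle\Delta\rangle\big)
\leq CN^{-1/500}+Ce^{2L-r}\to0.
\end{equation}

{\em Step 3: the end points.} By Theorem \ref{th:couple} and the choice of $\vartheta$, the vector
$z(0)$ is within $e^{-cr}$ of $(\cZ(1),\cZ(f_N))$ in $L_1$. Next, consider the vector
$$
\frac1{\bE Z_N}\Big(Z_N,\ \phi_{\ve\omega}\big(f_N(h)1_{\{0\con z_N\}}\big)\Big).
$$
To pass from it to $z(1)$, apply \eqref{TV}, replace $Q$ by $Q'$, replace $Q'$ by $\Pi$, and use
\eqref{close} to replace $f_N(h)$ by $f_N(B)$. The first and third operations produce errors of size
$e^{-cr}$ in $L_1$. The other two multiply each coordinate by $1+o(1)$, uniformly in $\omega$. By
Markov's inequality, the additive errors are $o(e^{-L})$ with probability tending to one. None of these
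changes affects $\bE H$ in the limit, so \eqref{deriv} proves \eqref{main} under the assumption of
Step 2.

Finally, $T=o(L)$. Passing to subsequences on which $T$ converges in $[0,\infty]$, and using Theorem
\ref{th:known}(1) if the limit is infinite, we find that $\bP(\log\cZ(1)\geq-L+2)\to1$. The case already
proved, applied to a smooth step function, then gives $\bP(\log(Z_N/\bE Z_N)\geq-L+1)\to1$. So a general
$G_N$ may be multiplied by a smooth cutoff that equals $0$ below $-L$ and $1$ above $-L+1$. This
completes the proof of Theorem \ref{th:main}.
\end{proof}

By Proposition \ref{prop:alpha}, $T$ is a positive multiple of $\ve^4N$.

\begin{corollary}
If $T\to T_0\in(0,\infty)$, then $Z_N/\bE Z_N$ converges in distribution to
$\sqrt{2\pi T_0}\,u(T_0,0)$, where $u$ solves \eqref{SHE}. If
$N^{-1/4}\ll\ve\leq N^{\delta-1/4}$, then \eqref{TW} holds.
\end{corollary}

\begin{proof}
Take $G_N$ depending only on the first argument. For the second claim, use
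$G_N(x)=G\big((x+T/24)/(T/2)^{1/3}\big)$ with smooth compactly supported $G$, and apply Theorem
\ref{th:known}(1).
\end{proof}

\begin{corollary}
Let $N^{-1/4}\ll\ve\leq N^{\delta-1/4}$. Under $\bE\phi_{\ve\omega}(\,\cdot\mid0\con z_N)$, the linear
interpolations of
$$
\frac nN\ \mapsto\ \frac{y_n}{(\sigma|\alpha|\,\ve N)^{2/3}}
$$
are tight in $C([0,1])$. Their values at each $t\in(0,1)$ converge to the non-degenerate law from
Theorem \ref{th:known}(2).
\end{corollary}

\begin{proof}
The function in question is $T^{-1/6}h$. The sequence $f_N$ in \eqref{main} is arbitrary, so the
averaged laws of $h$ and $T^{-1/2}S_T(T\,\cdot)$ are at distance $o(1)$ in the bounded Lipschitz metric.
This remains true after multiplication by $T^{-1/6}\leq1$. Now apply Theorem \ref{th:known}(2).
\end{proof}

\begin{remark}
For model \eqref{Ising} the constants are explicit. Let $\tau_i(x)$ be the decay rate of the connection
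probability when $x_e=x$ on the edges of type $i$ and $x_e=0$ on the others. By Jensen's inequality,
\eqref{loc}, and \eqref{LLN}, $\tau-\tau_i(x)\geq\alpha_ix-Cx^2$ for small $x$ of either sign. Thus
$\alpha_i=-\tau_i'(0)$ whenever the derivative exists. The exact solution \cite{Abraham} gives the
surface tension $2J_1+\log\tanh J_2$ for couplings $J_1,J_2$ across the two types of edges, and
$\sigma^2=1/\sinh\tau$. Hence $|\alpha|^2=4\coth^2(2J)$ and
$$
T=16\coth^4(2J)\,\sinh(2J+\log\tanh J)\,\ve^4N.
$$
\end{remark}

\section{Further Directions}
\label{sec:FD}

\subsection{Stronger Disorder}
The value of $\delta$ produced by the proof is small, and we have not tried to optimize it. The
comparison uses the estimate $\Delta=o(1)$, and therefore $\ve^3R=o(1)$, which is false for fixed $\ve$.
So the method cannot reach the original prediction of \cite{HH}.

\subsection{Other Geometries}
The geometry enters through Theorem \ref{th:OZ} and Proposition \ref{prop:loc}. We expect the argument
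to extend to tilted walls and to Dobrushin boundary conditions in a strip, given the corresponding
decomposition into pieces. A version of Theorem \ref{th:main} for several walls in the same environment
should lead to convergence to the directed landscape. These extensions are not proved here.

\end{document}
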